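# Einstein metrics from Coulomb energy minimization: connected sums of $S^2\times S^{n-1}$ and collapse in codimension one

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $B$ be a closed positive Einstein manifold of dimension $n\ge3$ without infinitesimal Einstein deformations. For every large $N$, surgery on $N$ circle fibres of $B\times S^1$ gives a manifold carrying a positive Einstein metric, and these metrics collapse to $B$. In particular, in every dimension $n+1\ge4$, the manifold $\#_k(S^2\times S^{n-1})$ is Einstein for all large $k$. In dimension four the metrics are not toric and converge to the round $S^3$. The proof is a variational reduction in the positions of $N$ Schwarzschild bubbles.

## 1. Introduction

### The problem and previous results

Besse [Be] asks whether Einstein manifolds are scarce or numerous. Natural test cases are the connected sums of products of spheres, on which Sha and Yang [SY] constructed metrics of positive Ricci curvature by surgery. We ask whether $\#_k(S^2\times S^{n-1})$ carries a positive Einstein metric.

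* In dimension five it does, by Sasakian geometry (Boyer, Galicki, Nakamaye and Kollár; see [BG, Kol]).
* In dimension four this was proved recently by Ozuch [O], Li–Sun [LS], Broder–Lafuente [BL] and Chu–Stern [CS]. They gave the first positive Einstein four-manifolds with unbounded $b_2$. All these metrics are toric, and Li and Sun determine the simply connected four-manifolds that carry toric Einstein metrics. Ozuch's metrics collapse to a two-dimensional disc, and their quotients realize all finite cyclic fundamental groups.
* In dimension at least six the problem was, to my knowledge, open for every $k\ge2$.

To my knowledge it was also unknown whether simply connected positive Einstein four-manifolds with large $b_2$ can be non-toric, and whether positive Einstein four-manifolds can collapse to a smooth closed three-manifold.

### Results

Let $(B,h)$ be closed and connected, of dimension $n\ge3$, with $\mathrm{Ric}_h=(n-1)h$. Call it *nondegenerate* if $\nabla^*\nabla-2\mathring R$ has no kernel on transverse traceless tensors. Spherical space forms are nondegenerate, since there this operator is $\nabla^*\nabla+2$. Let $B_N$ be $B$ with $N$ disjoint open balls removed, and put
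$$M_N(B)=\partial(B_N\times D^2)=(B_N\times S^1)\cup\bigsqcup_{N}(S^{n-1}\times D^2).$$

**Theorem.** *Let $(B,h)$ be nondegenerate. For every sufficiently large $N$, the manifold $M_N(B)$ carries a smooth metric $g_N$ with $\mathrm{Ric}(g_N)=(n-2)g_N$. Moreover:*

1. *$(M_N(B),g_N)\to(B,h)$ in the Gromov–Hausdorff sense.*
2. *The identity component of the isometry group of $g_N$ is $S^1$.*
3. *Every point is within distance $o(1)$ of a point where $|\mathrm{Rm}|\ge cN^{2/(n-2)}$, with $c>0$ independent of $N$.*

Van Kampen's theorem gives $\pi_1M_N(B)=\pi_1B$. For $B=S^n$, the product $B_N\times D^2$ is a boundary connected sum of $N-1$ copies of $S^{n-1}\times D^3$. Hence:

**Corollary.**

* *For every $n\ge3$ and all large $k$, the manifold $\#_k(S^2\times S^{n-1})$ carries a positive Einstein metric.*
* *For large $k$, the manifolds $\#_k(S^2\times S^2)$ carry non-toric positive Einstein metrics, which converge to the round $S^3$.*
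* *The fundamental group of each three-dimensional spherical space form, for example the binary icosahedral group, is the fundamental group of infinitely many closed positive Einstein four-manifolds.*

The threshold for $N$ is not made explicit, and small $k$ is not treated.

### Method

We use the idea by which Alessandroni and Kuwert [AK], following Ye and Pacard–Xu, construct small Willmore discs. One rescales to a model whose degeneracy comes from translations and solves the problem with the centre prescribed. One then shows that critical points of the resulting function of the centre are true solutions. Taking an *extremum* of that function avoids any nondegeneracy condition on the centre.

Here the model is the Riemannian Schwarzschild metric and there are $N\to\infty$ centres. The reduced function is close to a repulsive Coulomb energy. Its minimizers are not explicit and are not known to be nondegenerate, so the extremum argument is essential.

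The background $B\times S^1$ is not Einstein. The bubbles together play the role of the dust in Einstein's static universe. Replacing dust by black holes is an idea of Lindquist and Wheeler [LW], and Anderson [An] used Schwarzschild caps for surgery on short circles. The collective effect of the bubbles on the linearized operator is a "strange term" in the sense of [CM].

### Conventions

Fix a smooth $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Our $(n+1)$-manifolds carry the $O(2)$-action $\tau\mapsto\pm\tau+\text{const}$. Tensors are invariant unless stated otherwise. Thus, off the fixed set, $k=k_{00}d\tau^2+\bar k$, and vector fields have no $\partial_\tau$ component. Integrals are divided by the period of $\tau$. For explicit smooth objects, $O(r^\beta)$ includes the bounds $O(r^{\beta-j})$ on $j$-th derivatives.

Write $\delta=-\operatorname{div}$, $\delta^*X=\frac12L_Xg$ and $A=(n-1)(n-2)$. The action
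$$S(g)=\int(\mathrm{Scal}_g-A)\,dv_g$$
has gradient $\mathcal E(g)=-\mathrm{Ric}+\frac12(\mathrm{Scal}-A)g$, which vanishes exactly when $\mathrm{Ric}=(n-2)g$.

Put $\mathcal L[g]=S''(g)+\delta^*\delta$, where the Hessian is taken along affine lines and regarded as an operator on $L^2(g)$. Let $\mathcal L_0[g]$ be the same operator with $A$ replaced by $0$. Both are formally self-adjoint and elliptic. Indeed, by the Bianchi identity a null vector of the symbol is transverse; it is then traceless, and then zero.

## 2. Two linear models

### 2.1 The Schwarzschild metric

For $r=|x|\ge1$ in $\mathbb R^n$ and $f=r^{2-n}$, let
$$g_\Sigma=\Big(\frac{1-f}{1+f}\Big)^2d\tau^2+(1+f)^{4/(n-2)}|dx|^2 .$$
For a unique period $\ell$ of $\tau$, this is a smooth Ricci-flat metric on $\Sigma\cong S^{n-1}\times\mathbb R^2$. An invariant Killing field on $\{r<r_0\}$ preserves $|\partial_\tau|$, hence $r$, and so is a rotation.

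Fix a small $\alpha>0$. Let $C^{j,\alpha}_\beta$ be the scale-invariant Hölder space of tensors of size $r^\beta$. Let $C^{-1,\alpha}_{\beta-2}$ consist of the sums $\operatorname{div}P+Q$ with $P\in C^{0,\alpha}_{\beta-1}$ and $|Q|\le Cr^{\beta-2}$.

On invariant tensors, $\delta\delta^*$ and $\mathcal L_0[g_\Sigma]$ are asymptotic to constant coefficient elliptic systems on $\mathbb R^n$. We use the standard theory of such operators [LM, MP]:

* For $\beta\in(2-n,1)\setminus\{0\}$ they are Fredholm $C^{1,\alpha}_\beta\to C^{-1,\alpha}_{\beta-2}$. The range is the annihilator of the kernel in weight $2-n-\beta$.
* Kernel elements of negative weight are $O(r^{2-n+\alpha})$. Those of weight less than $1$ are constants plus terms of negative weight.

The divergence-form version follows from the usual one by first applying a local parametrix. The statements persist after adding a self-adjoint finite rank operator with smooth compactly supported kernel.

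Integration by parts shows that $\delta\delta^*$ has no decaying kernel. It is therefore surjective for all these $\beta$. For $0<\beta<1$ its kernel consists of fields $X_e=e+O(r^{2-n+\alpha})$, one for each $e\in\mathbb R^n$.

The next lemma is a linearized black hole uniqueness statement (compare [IK]). The proof borrows from [R, BM].

**Lemma 1.** *If $\mathrm{Ric}'_{g_\Sigma}(k)=0$ and $k=O(r^{2-n+\alpha})$, then $k=\delta^*X$ with $X=O(r^\alpha)$.*

*Proof.* For a metric $V^2d\tau^2+\bar g$ put
$$f=\frac{1-V}{1+V},\qquad \hat g=(1+f)^{-4/(n-2)}\bar g,\qquad y=f^{-2/(n-2)},\qquad W=\frac{|dy|^2_{\hat g}}{y}.$$
By the conformal change formulas, the Ricci-flat equations $\bar\Delta V=0$ and $V\overline{\mathrm{Ric}}=\bar\nabla^2V$ become
$$\mathrm{Scal}_{\hat g}=0,\qquad \hat\nabla^2y=\tfrac12W\hat g+\varphi\,\mathrm{Ric}_{\hat g},\qquad \varphi=\frac{y(y^{n-2}-1)}{n-2}.\tag{1}$$
Consequently $dW=(2\varphi/y)\mathrm{Ric}_{\hat g}(\nabla y,\cdot)$. For $g_\Sigma$, the metric $\hat g$ is Euclidean, $y=r^2$ and $W=4$.

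Let $\hat k,\dot y,\dot W,G$ be the variations of $\hat g,y,W,\mathrm{Ric}_{\hat g}$ induced by $k$. The tensor $G$ is traceless and divergence free. Hence $\operatorname{div}((y/\varphi)\nabla\dot W)=0$ on $r>1$.

Every smooth invariant metric has $|dV|=2\pi/\ell$ on the fixed sphere, so $\dot W=0$ at $r=1$. Also $\dot W=O(r^\alpha)$. Comparison with small multiples of the solution $r^{n-2}+r^{2-n}$ gives $\dot W=0$.

Write $\dot y=2rq$. Then $\dot W=0$ reads $2\partial_rq=\hat k_{rr}$, and $q=0$ at $r=1$. So $q=O(r^\alpha)$. The field $q\partial_r=(\dot V/V)\,V\nabla V/|\nabla V|^2$ is smooth on $\Sigma$. Subtracting its Lie derivative, we arrange $\dot y=0$ and $\hat k_{rr}=0$.

Next remove the mixed components of $\hat k$ with a field tangent to the spheres, found by integrating radially from infinity. This field is $O(r^\alpha)$. It is smooth on $\Sigma$, because the mixed components of $k$ are odd in the distance to the fixed sphere.

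Now $\hat k(\partial_r,\cdot)=0$ and $\hat k=O(r^{\alpha-1})$. In Cartesian components, (1) linearizes to $r\partial_r\hat k=\varphi G$. Taking the trace and the divergence shows that $\operatorname{tr}\hat k$ and $r\operatorname{div}\hat k$ are constant on rays, hence zero. Thus $G=-\frac12\Delta\hat k$, and each component $v$ of $\hat k$ solves
$$\operatorname{div}\big((1-r^{4-2n})\nabla v\big)=0.$$
The weight vanishes at $r=1$, and $v\to0$ at infinity. Testing with $(\pm v-c)_+$ for $c>0$ gives $v=0$. ∎

Put $Y_e=(1-\chi(r/2))e$ and $Z_e=\chi(r/R)\,\delta^*Y_e$. As $R\to\infty$,
$$\langle Z_e,\delta^*X_{e'}\rangle\to\langle\delta^*Y_e,\delta^*X_{e'}\rangle=\langle\delta^*X_e,\delta^*X_{e'}\rangle .$$
So this pairing is nondegenerate for large $R$, which we assume. With $e_j$ the standard basis, define
$$L_\Sigma k=\mathcal L_0[g_\Sigma]k+\sum_j\langle k,Z_{e_j}\rangle Z_{e_j}.$$

**Lemma 2.** *$L_\Sigma:C^{1,\alpha}_{2-n+\alpha}\to C^{-1,\alpha}_{-n+\alpha}$ is an isomorphism.*

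*Proof.* It suffices to show that a decaying solution of $L_\Sigma k=0$ vanishes. Pairing with the tensors $\delta^*X_e$ gives $\langle k,Z_{e_j}\rangle=0$ for all $j$. Taking the divergence then gives $\delta\delta^*\delta k=0$. Hence $\delta k=0$ and $\mathrm{Ric}'(k)=0$. By Lemma 1, $k=\delta^*X_e$ for some $e$. Nondegeneracy of the pairing gives $e=0$. ∎

We also need bounded solutions. For a constant tensor $c=c_{00}d\tau^2+\bar c$, let $\Lambda_c(x)=\frac12(\bar c-c_{00}I)x$. Solve $\delta\delta^*X=0$ with
$$X=(1-\chi(r/2))\Lambda_c+X_c',\qquad X_c'=O(r^{3-n+\alpha}).$$
We take $X_c'$ linear in $c$ and, by averaging, invariant under $x\mapsto-x$. Then
$$\Phi_c=c_{00}g_\Sigma+L_Xg_\Sigma=c+O(r^{2-n+\alpha})\tag{2}$$
satisfies $\mathrm{Ric}'(\Phi_c)=0$ and $\delta\Phi_c=0$. By parity, $\langle\Phi_c,Z_e\rangle=0$.

### 2.2 The homogenized operator

On $B\times S^1$ let $g_0=d\tau^2+h$, so that $\mathcal E(g_0)=(n-1)d\tau^2$. Define
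$$L_\infty=\mathcal L[g_0]+\mathcal A,\qquad \mathcal Av=-\tfrac12(n-1)(n-3)\,v_{00}\,d\tau^2 .$$
Let $H$ be the operator on functions on $B$ that acts on the $\lambda$-eigenspace of $-\Delta$ by
$$H(\lambda)=(n-2)^2+\frac{\lambda^2(\lambda-n)+A\lambda/2}{(\lambda-n+1)^2}.$$
By Lichnerowicz's bound, $\lambda=0$ or $\lambda\ge n$. So $H(\lambda)\ge c(1+\lambda)$ on the spectrum. Also $H=-\Delta+H_0$, where $H_0$ is a polynomial in $(-\Delta-n+1)^{-1}$. Hence $H_0$ is bounded on $L^q$ for $2\le q\le\infty$, and $H^{-1}:L^q\to W^{2,q}$ is bounded for $2\le q<\infty$.

**Lemma 3.** *$L_\infty$ is invertible. If $L_\infty v=(n-1)\psi\,d\tau^2$, then $v_{00}=-2(n-2)H^{-1}\psi$.*

*Proof.* For $g=V^2d\tau^2+\bar g$, the functional
$$S(g)-2\int V^{n-1}dv_h=\int V(\mathrm{Scal}_{\bar g}-A)\,dv_{\bar g}-2\int V^{n-1}dv_h$$
is critical at $g_0$, with Hessian $S''(g_0)+\mathcal A$. So for $v=2u\,d\tau^2+\bar v$,
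$$\tfrac12\langle L_\infty v,v\rangle=Q_B(\bar v)+\int u(\operatorname{div}\operatorname{div}\bar v-\Delta\operatorname{tr}\bar v)-A\int u^2+\tfrac12\|\delta\bar v\|^2 .$$
Here $Q_B$ is half the Hessian of $\int(\mathrm{Scal}-A)\,dv$ at its critical point $h$.

Since $h$ is Einstein, this form is block diagonal for the standard splitting into transverse traceless tensors, tensors $\delta^*\xi$ with $\operatorname{div}\xi=0$, and scalar modes (see [Be, Ch. 4]). The first block is nondegenerate by hypothesis. On the second the form equals $\frac12\|\delta\delta^*\xi\|^2$, which is positive.

Let $Y$ be a normalized eigenfunction with eigenvalue $\lambda=n+t>n$. Take $v=2uY\,d\tau^2+\phi Yh+\phi'\nabla^2Y$ with constants $u,\phi,\phi'$, and put $z=\phi-(t+1)\phi'$. The form equals
$$\frac A4t\phi^2+\frac\lambda2z^2+(n-1)\lambda u\,\frac{t\phi+z}{t+1}-Au^2 .$$
Eliminating $\phi$ and $z$ leaves $-\frac{n-1}{n-2}H(\lambda)u^2$.

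If $\lambda=n$, then $\nabla^2Y=-Yh$, and the same computation holds with $\phi$ absent. If $\lambda=0$, the form is $-\frac{An}4\phi^2-Au^2$, with the same result. Both claims follow. ∎

## 3. The problem with prescribed centres

### Scales

Let $\kappa>0$ be small, and put
$$m=\frac{\mathrm{Vol}(B)}N,\qquad d=\kappa m^{1/n},\qquad \varepsilon^{n-2}=\frac m{2|S^{n-1}|},\qquad r_*=d^{\,n/(n-1)},\qquad b=\frac1{2n+6}.$$
Then $\varepsilon\ll r_*\ll d$, and $\varepsilon^{n-2}$, $r_*^{n-1}$ and $d^n$ are all comparable to $m$.

We fix first $\kappa$ (Section 7), then $R$ (Section 6), then $\alpha$, and finally let $N$ be large. The symbol $\lesssim$ allows constants independent of $N$ and of the centres. The symbols $\lessapprox$ and $\tilde O$ also allow a factor $d^{-C\alpha}$, with $C$ depending only on $n$. They are used finitely many times, and we choose $\alpha$ so that all these factors are at most $d^{-b/4}$.

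### The glued metric

Let $p=(p_1,\dots,p_N)$ have mutual distances greater than $6d$. Near $p_i$ we use normal coordinates $x$ and write $r=r_i=|x|$. Let $h_p$ equal $h+\chi(r/2R\varepsilon)(|dx|^2-h)$ near each $p_i$, and $h$ elsewhere. Put
$$f=\sum_i\chi(r_i/d)(\varepsilon/r_i)^{n-2},\qquad g_p=\Big(\frac{1-f}{1+f}\Big)^2d\tau^2+(1+f)^{4/(n-2)}h_p$$
on $\{r_i\ge\varepsilon\text{ for all }i\}$, where $\tau$ has period $\varepsilon\ell$.

This is a smooth metric on a manifold $M_p\cong M_N(B)$. It is isometric to $\varepsilon^2g_\Sigma$ on $r_i\le2R\varepsilon$, and equals $g_0$ outside the sets $r_i\le2d$. Near $p_i$, let $g^\flat$ be given by the same formula with $|dx|^2$ in place of $h_p$. Then $g_p-g^\flat=O(r^2)$.

We use the cutoffs and weights
$$\zeta=1-\sum_i\chi(r_i/2\varepsilon),\qquad \eta_i=\chi(r_i/r_*),\qquad \eta=\sum_i\eta_i,$$
$$\rho=\min(d,r_1,\dots,r_N),\qquad \varpi=(d/\rho)^n,\qquad \sigma=1+\rho\varpi .$$
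On $M_p$ they satisfy
$$f\lesssim\rho^2\varpi\lesssim1,\quad |\mathrm{Rm}(g_p)|+\sigma^2\lesssim\varpi,\quad \rho\sigma\lesssim\min(1,d\varpi),\quad \eta\lesssim r_*\varpi,\quad|\nabla\eta|\lesssim\varpi.\tag{3}$$
Also $\sigma\lesssim1$ where $\rho\ge r_*/2$.

### The Coulomb energy

Define a radial function $s$ on $\mathbb R^n$ by
$$ms=-\Delta U,\qquad U=\tfrac2{n-2}\big(1-\chi(r/d)\big)(\varepsilon/r)^{n-2}.$$
It is supported in $d\le r\le2d$, has integral $1$, and is $d^{-n}$ times a fixed function of $x/d$. Let $s_i$ be its copy at $p_i$. Put
$$\mu=m\sum_is_i,\qquad w=H^{-1}(\mu-1),\qquad E(p)=\tfrac12\int_B(\mu-1)w,\qquad \gamma=d+\|w\|_{C^1}.$$
We work on the open set
$$\Omega=\{p:\ \operatorname{dist}(p_i,p_j)>6d\text{ for }i\ne j,\ \ E(p)<2d\}.$$
There $\|w\|_{L^2}\lesssim d^{1/2}$. Since $|\mu|\lesssim1$, also $\|w\|_{C^{1,1/2}}+\sup|\Delta w|\lesssim1$. Interpolation gives
$$\gamma\lesssim d^{\,b}\quad\text{on }\Omega.\tag{4}$$
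In particular $m\sum\delta_{p_i}\rightharpoonup dv_h$, uniformly on $\Omega$.

The tensor $-\mathrm{Ric}+\frac12\mathrm{Scal}\,g$ of $g^\flat$ vanishes off the annulus $d\le r\le2d$. On the annulus, linearizing in $f$ shows that it equals
$$-\tfrac{2(n-1)}{n-2}\,\Delta f\,d\tau^2+O(d^2)=-(n-1)ms\,d\tau^2+O(d^2).\tag{5}$$

For $r\ge2\varepsilon$, $r^2$ times the curvature is a smooth function of the scale-invariant 2-jets of $f$ and $h_p-|dx|^2$. Its mixed second difference in these two arguments is bounded by the product of their sizes. We call this the *mixed difference estimate*. It gives
$$\mathcal E(g_p)=(n-1)\zeta(1-\mu)\,d\tau^2+O(\rho^2\varpi).\tag{6}$$
At points with $r_i\ge r_*$, the derivative of the error with respect to $p_i$ is likewise $O(\rho\varpi)$.

### The constrained functional

Let $\Pi$ be the $L^2(g_p)$-orthogonal projection onto the complement of $\{\zeta K: K\text{ a Killing field of }B\}$. For $e\in T_{p_i}B$ put $Z_{i,e}=\chi(r_i/R\varepsilon)\,\delta^*(\zeta e)$. Define $a_i(k)\in T_{p_i}B$ by
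$$a_i(k)\cdot e=\varepsilon^{-n}\langle k,Z_{i,e}\rangle .$$
This measures the displacement of the $i$-th bubble from $p_i$, and replaces the barycenter of [AK]. With $\delta$ and all norms taken with respect to $g_p$, set
$$\mathcal S_p(k)=S(g_p+k)+\tfrac12\|\Pi\delta k\|^2+\tfrac12\varepsilon^n\sum_i|a_i(k)|^2 .$$
Its gradient is $\mathcal E(g_p)+Lk+\mathcal N(k)$, where $\mathcal N$ is at least quadratic and
$$Lk=\mathcal L[g_p]k+\sum_iZ_{i,a_i(k)}-\delta^*(1-\Pi)\delta k .$$

Let $|T|_\alpha(x)$ be the scale-invariant $C^\alpha$ norm on a ball of radius comparable to $\rho(x)$. Away from the fixed spheres, the circle is unwrapped for this purpose. Define
$$\|k\|_X=\sup|k|+\sup\sigma^{-1}|\nabla k|_\alpha,\qquad \|J\|_Y=\inf_{J=\operatorname{div}P+Q}\big(\sup\sigma^{-1}|P|_\alpha+\sup\varpi^{-1}|Q|\big).$$

One integration by parts gives
$$S(g_p+k)=S(g_p)+\langle\mathcal E(g_p),k\rangle+\int\big(\nabla k*\nabla k+\mathrm{Rm}*k*k+k*k\big),\tag{7}$$
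where the contractions have coefficients depending smoothly on $k$. By (3), for small $k$ and $k'$,
$$\|\mathcal N(k)-\mathcal N(k')\|_Y\lesssim(\|k\|_X+\|k'\|_X)\|k-k'\|_X.\tag{8}$$

For a normalized Killing field $K$ we have $|\delta^*(\zeta K)|\lesssim\rho\varpi$, and $\int\rho\varpi\lesssim d$. So $(1-\Pi)\delta k=\zeta K$ with $|K|\lesssim d\|k\|_X$. The last term of $L$ therefore has norm $\lesssim d^2$ from $X$ to $Y$. We absorb it in the errors of the next section.

## 4. Solving the constrained problem

Call $J$ *exterior* if $J=\operatorname{div}P+Q$ with $P$ and $Q$ supported in $\{\rho\ge r_*\}$. Let $\|J\|_e$ be the infimum above, taken over such representations. An exterior source is also a source on $B\times S^1$, and using the divergence of $g_0$ gives an equivalent norm.

Interior estimates at scale $d$ give $|\nabla w|_\alpha\lesssim\gamma$. From $\mu-1=-\operatorname{div}\nabla w+H_0w$ and (3) we obtain
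$$\|(1-\eta)(\mu-1)v\|_e\lesssim\gamma\|v\|_{C^1}.\tag{9}$$
Put $J_0=(n-1)(1-\eta)(1-\mu)d\tau^2$. By (6) and (9),
$$\|J_0\|_e\lesssim\gamma,\qquad\|\mathcal E(g_p)-J_0\|_Y\lesssim r_*\le d^{\,b}\gamma.\tag{10}$$

Rescale (2) to size $\varepsilon$ and cut it off as follows:
$$\Phi^\flat_c=c_{00}g^\flat+L_{X^\flat}g^\flat,\qquad X^\flat=\zeta\Lambda_c+\chi(r/d)X'_c .$$
Then $\Phi^\flat_c=\Phi_c$ for $r\le d$ and $\Phi_c^\flat=c$ for $r\ge2d$. Moreover $\Phi^\flat_c-\zeta c=\tilde O(\rho^2\varpi|c|)$. For a tensor $v$ on $B\times S^1$ put $c_i=v(p_i)$ and
$$\mathcal Tv=\zeta v+\sum_i(\Phi^\flat_{c_i}-\zeta c_i).$$

**Lemma 4.** *Let $J$ be exterior and $v=L_\infty^{-1}J$. Then*
$$\|v\|_{C^{1,\alpha}}+\|\mathcal Tv\|_X\lessapprox\|J\|_e,\qquad\|L\mathcal Tv-J\|_Y\lessapprox d^{\,b}\|J\|_e.$$

*Proof.* Normalize $\|J\|_e=1$. Then $\|P\|_{C^\alpha(B)}\lesssim r_*^{-\alpha}$ and $|Q|\lesssim\min(\varpi,r_*^{-1})$. Considering separately $t\le r_*$, $r_*\le t\le d$ and $t\ge d$, we find for every ball of radius $t$
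$$\int_{B_t}\min(\varpi,r_*^{-1})\lesssim r_*^{-\alpha}|\log d|\;t^{n-1+\alpha}.\tag{11}$$
The $j$-th derivatives of the Green kernel of $L_\infty$ are $O(\operatorname{dist}^{2-n-j})$. Schauder estimates for $P$, and dyadic summation of (11) for $Q$, give $\|v\|_{C^{1,\alpha}}\lessapprox1$. The bound on $\mathcal Tv$ follows.

Write $\mathcal L=\mathcal L[g_p]$. The difference $\mathcal L\mathcal Tv-\zeta\mathcal L[g_0]v$ is supported in the sets $r_i\le2d$. There, with $c=c_i$, it equals
$$(\mathcal L-\mathcal L[g_0])\big(\zeta(v-c)\big)+\big[\mathcal L[g_0],\zeta\big](v-c)+\Big((\mathcal L-\mathcal L_0[g^\flat])\Phi_c^\flat-\zeta\mathcal L[g_0]c\Big)+\mathcal L_0[g^\flat]\Phi^\flat_c .$$
Since $|v-c|\lessapprox r$, the first two terms have the form $\operatorname{div}\tilde O(\rho^2\varpi)+\tilde O(\rho\varpi)$. The flat operator annihilates $c$, so the third term is $\tilde O(\rho^2\varpi)$ by the mixed difference estimate. All three have $Y$-norm $\lessapprox d$.

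The fourth term is supported in $d\le r\le2d$. There $\delta\Phi_c^\flat=\tilde O(d)$, so its gauge part is $\operatorname{div}\tilde O(d)$. For its other part, consider the contravariant tensor density $\mathfrak E(g)=(-\mathrm{Ric}+\frac12\mathrm{Scal}\,g)^\sharp dv_g$. It is natural under diffeomorphisms and homogeneous of degree $(n-3)/2$. Hence
$$\mathfrak E'(\Phi_c^\flat)=\tfrac{n-3}2\,c_{00}\,\mathfrak E(g^\flat)+L_{X^\flat}\mathfrak E(g^\flat).$$
By (5), the last term is $-(n-1)\operatorname{div}(msX^\flat)\,\partial_\tau^2+\tilde O(d^2)$, and $|X^\flat|\lessapprox d$. So the fourth term equals $ms_i\,\mathcal Ac_i$ up to $Y$-norm $\tilde O(d)$.

Since $\zeta\mathcal L[g_0]v=J-\zeta\mathcal Av$, we have shown that $\mathcal L\mathcal Tv-J=\zeta(\mu-1)\mathcal Av$ up to $Y$-norm $\tilde O(d)$. The right side has norm $\lessapprox\gamma\lesssim d^b$, by (3), (9) and (4).

Finally $a_i(\Phi^\flat_{c_i})=0$, so $Z_{i,a_i(\mathcal Tv)}=\tilde O(\varepsilon\varpi)$. ∎

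**Lemma 5.** *$L:X\to Y$ is invertible and $\|L^{-1}\|\lessapprox1$.*

*Proof.* Let $J=\operatorname{div}P+Q$ have norm at most $1$, and put $J_i=\operatorname{div}(\eta_iP)+\eta_iQ$. On the support of $\eta_i$ we have $\sigma\lesssim\varepsilon^{n-2}r^{1-n}$ and $\varpi\lesssim\varepsilon^{n-2}r^{-n}$. Lemma 2, rescaled, gives $k_i$ with $L_\Sigma k_i=J_i$ and
$$|k_i|+r|\nabla k_i|_\alpha\lesssim(\varepsilon/r)^{n-2-\alpha}.$$

Let $\chi_i=\chi(2r_i/d)$. On $r\le d$,
$$(\mathcal L[g_p]-\mathcal L_0[g^\flat])k=\operatorname{div}O(r^2|\nabla k|+r|k|)+O(r|\nabla k|+|k|).$$
Hence $L(\chi_ik_i)=J_i+C_i$ up to $Y$-norm $\tilde O(d)$. The commutator $C_i=[\mathcal L_0[g^\flat],\chi_i]k_i$ is supported in $d/2\le r_i\le d$ and satisfies $|C_i|\lessapprox1$.

The source $J^e=J-\sum(J_i+C_i)$ is therefore exterior, with $\|J^e\|_e\lessapprox1$. By Lemma 4, the tensor $k=\sum\chi_ik_i+\mathcal TL_\infty^{-1}J^e$ satisfies $\|k\|_X\lessapprox1$ and $\|Lk-J\|_Y\lessapprox d^b$. Iterating gives surjectivity with the stated bound. Self-adjointness gives injectivity. ∎

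**Proposition 6.** *For $p\in\Omega$, the functional $\mathcal S_p$ has a smooth critical point $k=k_p$, depending smoothly on $p$, with $\|k\|_X\lessapprox\gamma$. On each annulus $d\le r_i\le2d$,*
$$\|k_{00}+2(n-2)w\|_{C^1}\lessapprox d^{\,b}\gamma.\tag{12}$$

*Proof.* By (4), (8), (10) and Lemma 5, the map $k\mapsto-L^{-1}(\mathcal E(g_p)+\mathcal N(k))$ is a contraction of the ball of radius $d^{b/2}$. Its fixed point satisfies $\|k\|_X\lessapprox\gamma$, and is smooth by elliptic regularity. After identifying nearby manifolds $M_p$, the implicit function theorem gives smooth dependence on $p$.

Let $v=L_\infty^{-1}J_0$. By (8), (10) and Lemmas 4 and 5, $\|k+\mathcal Tv\|_X\lessapprox d^b\gamma$. On the annuli, $\|\mathcal Tv-v\|_{C^1}\lessapprox d\gamma$.

Since $\eta\lesssim r_*\min(\varpi,r_*^{-1})$, estimate (11) shows that dropping the factor $1-\eta$ from $J_0$ changes $v$ by $\tilde O(r_*)$ in $C^1$. Lemma 3 now gives (12). ∎

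Define the *reduced action* $F(p)=\mathcal S_p(k_p)$. Since $k_p$ is critical,
$$\partial_t|_{0}F(p(t))=\partial_t|_0\,\mathcal S_{p(t)}(k_t)\tag{13}$$
for *any* smooth family $k_t$ on $M_{p(t)}$ with $k_0=k_p$. The next two sections use two different families.

## 5. The gradient of the reduced action

**Proposition 7.** *On $\Omega$, $\ |\nabla_{p_i}(F-2AE)|\lessapprox m\,d^{\,b}\gamma$ for every $i$.*

*Proof.* Move $p_i$ along a geodesic with unit velocity $e$. Let $x_t$ be normal coordinates at $p_i(t)$ in a parallel frame. We use three facts.

* The map $x_t^{-1}\circ x_0$ has velocity $e+O(r^2)$.
* In the coordinates $x_t$, both $g_{p(t)}$ and $g_0$ have $t$-derivative $O(r^2)$. The former is constant on $r\le2R\varepsilon$.
* At a fixed point of $B$ with $r\ge r_*$, we have $\partial_tg_{p(t)}=O(\rho\varpi)$. This vanishes for $r\ge2d$.

Choose diffeomorphisms $\Psi_t:M_p\to M_{p(t)}$ equal to $x_t^{-1}\circ x_0$ on $r\le r_*$ and to the identity on $r\ge2r_*$. On the shell in between, let their velocity be $O(1)$ with gradient $O(1/r_*)$.

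Let $k_t$ be the push-forward of $k$ on $r\le r_*$, and let $k_t=k$ on $r\ge2r_*$. On the shell, define its components in the coordinates $x_0$ by $k_t\circ\Psi_t=\Theta_tk$. Here the matrix $\Theta_t$ interpolates, by a cutoff, between the action of $d(x_t^{-1}\circ x_0)$ and the identity. Thus $\partial_t\Theta_t=O(r)$.

By *rate* we mean the $t$-derivative along the trajectories of $\Psi_t$. We differentiate the terms of (7) and the two added terms of $\mathcal S_p$, writing $\|k\|=\|k\|_X$.

*The constant term.* Apply the first variation formula to $S(g_{p(t)})-S(g_0)$ on $|x_t|\le3d$, in the coordinates $x_t$. The boundary terms cancel, and both tensors $\mathcal E$ are bounded. The derivative is $O(md^2)$.

*The linear term.* The region $r\le r_*$ contributes $O(r_*^n\|k\|)$.

On the shell, by (6), the integrand relative to $dv_{g_0}$ is a constant of size $O(\|k\|)$ plus $O(r_*\|k\|)$. Its rate is $O(\|k\|)$. The Jacobian of $\Psi_t$ has rate $O(1/r_*)$, but the total volume of the shell has rate only $O(r_*^{n+2})$. So the shell also contributes $O(r_*^n\|k\|)$.

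By (6), the region $r\ge2r_*$ contributes
$$-(n-1)\int\dot\mu\,k_{00}\,dv_h+O(md\|k\|).$$
Now $|\dot\mu|\lesssim1/d$ on one annulus, and $|\int\dot\mu\,dv_h|\lesssim md^2$. By (12), the last display equals $2A\int\dot\mu\,w+\tilde O(md^b\gamma)$. Finally $\int\dot\mu\,w=\dot E$.

*The higher terms.* Let $q$ be the last integrand in (7) plus $\frac12|\delta k|^2$, and put $\vartheta=\chi(2|x_t|/r_*)$. In the coordinates $x_t$, the derivative of $\int\vartheta q$ is
$$\lesssim\|k\|^2\int_{r\le r_*}(1+r\sigma)^2\lesssim m\|k\|^2 .$$

In $\int(1-\vartheta)q$, write near $p_i$
$$\mathrm{Rm}(g_p)=\mathrm{Rm}(g_0)+\nabla^0\Gamma+\Gamma*\Gamma,$$
where $\Gamma=O(\rho\varpi)$ is the difference of the two connections. It is bounded on $r\ge r_*/2$. Integrate the term $\nabla^0\Gamma$ by parts. The integrand then consists of terms of the types
$$\nabla^0k*\nabla^0k,\qquad\Gamma*k*\nabla^0k,\qquad\Gamma*\Gamma*k*k,\qquad k*k,\qquad\nabla\vartheta*\Gamma*k*k.$$
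The first four have rate $O(\|k\|^2/r_*)$ on $r\le2r_*$, and rate $O(\varpi\|k\|^2)$ on $2r_*\le r\le2d$. The fifth is supported where $\Psi_t=x_t^{-1}\circ x_0$, and has rate $O(\|k\|^2)$. The total is $\lesssim m|\log d|\,\|k\|^2$.

The same three regions show that the numbers $\langle\delta k,\zeta K\rangle$ have derivative $\lesssim m|\log d|\,\|k\|$. They also show that the Gram matrix of the fields $\zeta K$ has derivative $\lesssim m$. So replacing $\delta k$ by $\Pi\delta k$ costs $\tilde O(m\|k\|^2)$. All the $|a_j(k_t)|$ are constant.

Since $\|k\|\lessapprox\gamma\lesssim d^b$ and $\gamma\ge d$, the claim follows from (13). ∎

## 6. Critical points of $F$ give Einstein metrics

In this section $C$ is independent of $R$, and $\|\cdot\|$ is the $L^2$ norm.

Let $v$ be a function on $B$ or $M_p$, not necessarily invariant, and let $v_i$ be its mean on $d\le r_i\le2d$. Hardy's inequality, which follows from Poincaré's inequality on dyadic shells because $n\ge3$, gives
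$$\sum_i\int_{r_i\le2d}r_i^{-2}|v-v_i|^2+m\sum_iv_i^2\le C\|v\|_{H^1}^2 .$$
Consequently, for fixed $t\ge1$,
$$\|\sigma v\|_{L^2(\rho\ge\varepsilon)}\le C\|v\|_{H^1},\qquad\|\rho\varpi v\|_{L^2(\rho\ge t\varepsilon)}\le(Ct^{1-n/2}+o(1))\|v\|_{H^1}.\tag{14}$$
On $B$ we also get
$$m\sum_i\big(\text{mean of }|v|\text{ on }B(p_i,\varepsilon)\big)^2\le C\|v\|^2_{H^1}.\tag{15}$$

Let $\omega$ be a vector field on $M_p$ and let $a_i\in T_{p_i}B$. Put
$$\nu^2=\|\omega\|_{H^1}^2+m\sum_i|a_i|^2,\qquad p_i(t)=\exp(-ta_i).$$
Let $\Psi_t:M_p\to M_{p(t)}$ be the flow of $\omega$ followed by a second diffeomorphism. The latter equals $x_t^{-1}\circ x_0$ on $r_i\le2\varepsilon$ and the identity on $\rho\ge4\varepsilon$, and its velocity is $1-\zeta$ times that of $x_t^{-1}\circ x_0$. Then
$$D:=\tfrac12\partial_t|_0\Psi_t^*g_{p(t)}=\delta^*\omega+\sum_iD_i ,$$
where $D_i$ is supported in $r_i\le2d$ and
$$|D_i|\le C\rho\varpi|a_i|,\qquad D_i=\delta^*(\zeta a_i)+O(r|a_i|)\ \text{ on }r_i\le2R\varepsilon.\tag{16}$$
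In particular $\|D\|\le C\nu$.

**Lemma 8.** *Suppose that $\Pi\omega=\omega$, or that all $a_i$ vanish. If $R$ and then $N$ are large, then $\nu\le C\|D\|$.*

*Proof.* Let $4\le R_0\le R$. In this proof $C$ is independent of $R_0$, while $C'$ may depend on it.

On $r_i\le2R_0\varepsilon$ put $\xi_i=\omega+\zeta a_i$. Korn's inequality on this compact piece of $\Sigma$ gives a rotation field $\mathfrak r_i$ with
$$\|\nabla(\xi_i-\mathfrak r_i)\|+\varepsilon^{-1}\|\xi_i-\mathfrak r_i\|\le C'\|\delta^*\xi_i\| .$$
Define a field $\xi$ on $B$ by $\xi=\omega$ outside the balls $B(p_i,2R_0\varepsilon)$, and inside them by
$$\xi=-a_i+\mathfrak r_i+\big(1-\chi(r_i/R_0\varepsilon)\big)(\xi_i-\mathfrak r_i).$$

By (15), $\xi$ controls the $a_i$. Its gradient on $B(p_i,R_0\varepsilon)$ controls $\mathfrak r_i$. With (14) and (16) this gives
$$\nu\le C\|\xi\|_{H^1(B)}+C'\|D\|+o(1)\nu .$$

Outside the balls,
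$$|\delta_h^*\xi|\le C|D|+C\rho\varpi|\omega|+C\sum|D_i|+(CR_0^{2-n}+o(1))|\nabla\omega| .$$
Inside them, $-a_i+\mathfrak r_i$ is a Euclidean Killing field. So (14) and (16) give
$$\|\delta_h^*\xi\|\le C'\|D\|+(CR_0^{1-n/2}+o(1))\nu .$$

By Korn's inequality on $B$, we can write $\xi=K+\xi'$ with $K$ Killing and $\|\xi'\|_{H^1}\le C\|\delta_h^*\xi\|$. We claim that $\|K\|\le C\|\xi'\|_{H^1}+o(1)\nu$.

If $\Pi\omega=\omega$, this follows from $\langle\xi,K\rangle_B=\langle\omega,\zeta K\rangle+o(1)\nu\|K\|$. If all $a_i$ vanish, then $\xi$ has coordinate mean zero on each $B(p_i,\varepsilon)$. The claim then follows from (15) applied to $\xi'$, together with $m\sum|K(p_i)|^2=(1+o(1))\|K\|^2$.

Combine these estimates, fix $R_0$ large, and absorb the small multiples of $\nu$. ∎

**Proposition 9.** *Let $R$ and then $N$ be large. If $p\in\Omega$ is a critical point of $F$, then $g=g_p+k_p$ satisfies $\mathrm{Ric}(g)=(n-2)g$.*

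*Proof.* Take $\omega=\Pi\delta k$ and $a_i=a_i(k)$. By the equation for $k$, the $L^2(g_p)$-gradient of $S$ at $g$ is $-T$, where
$$T=\delta^*\omega+\sum_iZ_{i,a_i}.$$
So it suffices to show that $\nu=0$.

Use (13) with $k_t=(\Psi_t)_*g-g_{p(t)}$. The value of $S$ is constant along this family. Hence the derivatives of the two added terms of $\mathcal S_p$ sum to zero.

Pull the first added term back by $\Psi_t$. The background metric then has derivative $2D$, and $k_t$ has derivative $-2D$. The variation of $k_t$ contributes $-2\langle\delta^*\omega,D\rangle$.

The variation of the operator $\delta$ has the form $D*\nabla k+\nabla D*k$. We integrate by parts, and use $|\omega|\lesssim\sigma\|k\|_X$ for the variation of the inner product. These contributions are
$$\lesssim\|k\|_X\int|D|\,(\sigma|\omega|+|\nabla\omega|)\lesssim\|k\|_X\nu^2 .$$
The variation of $\Pi$ contributes the pairing of $\omega$ with $\partial_t\Psi_t^*(\zeta K)$, where $\zeta K=(1-\Pi)\delta k$. By (14), this is also $\lesssim\|k\|_X\nu^2$.

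For the second added term use the coordinates $x_t$. In them $Z_{i,e}$, and the background metric on its support, are constant. There $\dot k=-2D-L_{\xi_i}k$, where $\xi_i=\omega+\zeta a_i+O(r^2|a_i|)$ is the velocity of $\Psi_t$ in these coordinates. The derivative is therefore $-2\sum\langle Z_{i,a_i},D\rangle+O(\|k\|_X\nu^2)$.

Thus $\langle T,D\rangle=o(1)\nu^2$. By (16), $\|T-D\|\le(CR^{1-n/2}+o(1))\nu$. Lemma 8 gives
$$\nu^2\le C\|D\|^2\le(CR^{1-n/2}+o(1))\nu^2 .$$
For $R$ large this forces $\nu=0$. ∎

## 7. The reduced action has an interior minimum

**Proposition 10.** *If $\kappa$ is small, depending only on $(B,h)$, then for all large $N$ the function $F$ has a local minimum in $\Omega$.*

*Proof.* Consider the compact set
$$\mathcal K=\{p:\ \operatorname{dist}(p_i,p_j)\ge20d\text{ for }i\ne j,\ \ E(p)\le d\}\subset\Omega .$$
By [GL], for large $N$ one can partition $B$ into $N$ sets of equal volume, each containing a ball of radius $cN^{-1/n}$ and contained in a ball of radius $CN^{-1/n}$. For the centres of the inner balls, Poincaré's inequality gives $\|\mu-1\|_{H^{-1}}\lesssim d$, so $E\lesssim d^2$. Hence $\mathcal K\neq\emptyset$ if $\kappa$ is small.

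Let $p$ minimize $F$ on $\mathcal K$, and let $\gamma=\gamma(p)$. We show that both constraints are strict at $p$.

**Step 1: moving one point.** Centre $U$ at a point $x\in B$ and cut it off at a fixed radius. Let $s_x$ be the copy of $s$ at $x$. Then
$$\|HU-ms_x\|_{L^{2n}}\lesssim m\|(r+d)^{2-n}\|_{L^{2n}}\lesssim d^{5/2},$$
and therefore
$$\|mH^{-1}s_x-U\|_{C^1}\lesssim d^{5/2}.\tag{17}$$
Put $w_i=w-mH^{-1}s_i$. By (17), $|w-w_i|\lesssim d^2$ and $\|w_i\|_{C^1}\lesssim\gamma$.

Let $x$ have distance at least $7d$ from all $p_j$ with $j\ne i$. Let $p^x$ be $p$ with $p_i$ replaced by $x$. Then $E(p^x)=E(p)+O(m\gamma)$, so $p^x\in\Omega$, and $\gamma(p^x)\lesssim\gamma$. In normal coordinates at $x$,
$$m^{-1}\nabla_xE(p^x)=\int s\,\nabla(w_i+mH^{-1}s_x)+O(d\gamma).$$

The self-interaction is $o(d)$, by (17) and the symmetry of $U$. On $B(x,4d)$ we have $\Delta w_i=1+O(\gamma)$. By scaled $W^{2,2n}$ estimates, on $B(x,3d)$ the function $w_i-r^2/2n$ is a Euclidean harmonic function plus a function with gradient $O(d\gamma)$. The mean value property and Proposition 7 give
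$$m^{-1}\nabla_xE(p^x)=\nabla w_i(x)+o(\gamma),\qquad(2Am)^{-1}\nabla_xF(p^x)=\nabla w_i(x)+o(\gamma).$$

Now let $x$ have distance at least $20d$ from all $p_j$ with $j\neq i$. Either $E(p^x)>E(p)$, or else $p^x\in\mathcal K$ and $F(p^x)\ge F(p)$. Join $p_i$ to $x$ by a path of length at most $4\operatorname{dist}(x,p_i)$ that avoids the disjoint balls $B(p_j,7d)$. Integrating along it gives, in either case,
$$w_i(x)\ge w_i(p_i)-\theta\operatorname{dist}(x,p_i),\tag{18}$$
where $0<\theta=o(\gamma)$ is independent of $i$ and $x$.

**Step 2: changing the bump.** Let $s'\ge0$ be smooth and radial with integral $1$, supported in $r\le40d$, and equal to $d^{-n}$ times a fixed function of $x/d$. The Euclidean Newtonian potential of $m(s'-s)$ is $O(d^2)$. It vanishes outside any centred ball containing both supports.

Add a copy of this potential at each $p_j$, $j\ne i$, to $w_i$. The result $w_i'$ satisfies
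$$|w_i'-w_i|\lesssim d^2,\qquad-\Delta w_i'=m\sum_{j\ne i}s_j'-1+o(1).\tag{19}$$

**Step 3: $\gamma\lesssim d$.** For $y\in B$ let $\psi_y=(\operatorname{dist}(\cdot,y)^2+4n^2\theta^2)^{1/2}$. Laplacian comparison gives $\theta\Delta\psi_y\le\frac12$ in the barrier sense.

Choose $s'\ge c_nd^{-n}$ on $r\le20d$, and take $\kappa$ so small that $c_n\kappa^{-n}\ge3$. By (19), the minimum of $w_i'+\theta\psi_{p_i}$ is not attained within $20d$ of any $p_j$ with $j\ne i$. So (18) applies at the minimum point, and we get
$$w(y)\ge w(p_i)-\theta\operatorname{dist}(y,p_i)-C(\theta^2+d^2)\quad\text{for all }y\text{ and }i.\tag{20}$$

Fix $y$, and let $x_0$ maximize $w-\theta\psi_y$. Then $\Delta w(x_0)\le\frac12$. Since $\Delta w=1-\mu+o(1)$, the point $x_0$ lies within $2d$ of some $p_i$. Hence $w(x_0)\le w(p_i)+2d\gamma$. With (20), this gives
$$w(x)-w(y)\le\theta\operatorname{dist}(x,y)+C(\theta^2+d\gamma)\quad\text{for all }x,y.$$

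Since $|\Delta w|\lesssim1$, the interior gradient estimate at scale $(\theta^2+d\gamma)^{1/2}$ yields $|\nabla w|\lesssim\theta+\sqrt{d\gamma}$. The mean of $w$ is $O(d^2)$. Thus $\gamma\lesssim o(\gamma)+\sqrt{d\gamma}$, and so $\gamma\lesssim d$.

It follows that $E(p)\lesssim d^2$, so $E(p)<d$. It also follows that $\theta=o(d)$.

**Step 4: separation.** We adapt Lieb's separation argument for Coulomb minimizers (see [PS]). This time take $s'$ supported in $r\le2d$. Let $x_*$ be any minimum point on $B$ of
$$w_i'+\theta\operatorname{dist}(\cdot,p_i).$$
Suppose that $\operatorname{dist}(x_*,p_j)\le20d$ for some $j\ne i$. Rescale $B(p_j,40d)$ by $d^{-1}$, and put $W=d^{-2}(w_i'-w_i'(x_*))$.

Then $W\ge-o(1)$ on the rescaled ball. By (19), $-\Delta W\ge\kappa^{-n}d^ns_j'-2$, where $d^ns'_j$ is a fixed nonnegative bump of integral $1$. The rescaled metrics converge to the Euclidean one. Comparison with the Dirichlet problem gives
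$$0=W(x_*)\ge c_n\kappa^{-n}-C_n-o(1),$$
which is false for small $\kappa$.

So every minimum point $x_*$ has distance greater than $20d$ from all $p_j$ with $j\ne i$. At both $x_*$ and $p_i$ we have $w_i'=w_i$. By (18), $p_i$ is then itself a minimum point. Hence $\operatorname{dist}(p_i,p_j)>20d$ for all $j\ne i$.

Both constraints are strict, so $p$ is an interior point of $\mathcal K$. ∎

## 8. Proof of the Theorem

Let $p$ be given by Proposition 10. By Proposition 9, $g_N=g_p+k_p$ is a smooth metric on $M_N(B)$ with $\mathrm{Ric}=(n-2)g_N$. Also $\|k_p\|_X\to0$.

**(1)** It suffices to treat $g_p$. The projection $M_p\to B$ is $(1+o(1))$-Lipschitz, its image is $\varepsilon$-dense, and its fibres have length $O(\varepsilon)$. On $\rho\ge r_*$ we have $g_p=(1+o(1))g_0$. A minimizing geodesic of $B$ meets $O(1/d)$ of the balls $B(p_i,r_*)$. Going around them adds length $O(r_*/d)=o(1)$. This proves the convergence.

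**(2)** Let $K$ be any Killing field of $g_N$, not assumed invariant. Bochner's formula gives $\|\nabla K\|^2=(n-2)\|K\|^2$. We have $|\partial_\tau|\lesssim1$ and $|\nabla\partial_\tau|\lesssim\sigma$. So (14) yields $\|[\partial_\tau,K]\|\lesssim\|K\|$.

The operator $[\partial_\tau,\cdot]$ is skew on Killing fields, and its nonzero eigenvalues have modulus at least $2\pi/(\varepsilon\ell)$. Hence $[\partial_\tau,K]=0$ for large $N$.

Split $K$ under the reflection $\tau\mapsto-\tau$. The odd part has the form $\psi\,\partial_\tau$, and the Killing equation makes $\psi$ constant. The even part is an invariant field $\omega$ with $L_\omega g_p=-L_\omega k_p$. By (14), $\|\delta^*\omega\|=o(1)\|\omega\|_{H^1}$. Lemma 8, with all $a_i=0$, gives $\omega=0$.

**(3)** The rescaled metrics $\varepsilon^{-2}g_N$ on $r_i\le4\varepsilon$ converge to $g_\Sigma$ in $C^{1,\alpha}$, uniformly in $i$. They are Einstein, so they converge smoothly in harmonic coordinates. As $g_\Sigma$ is not flat, each of these sets contains a point with $|\mathrm{Rm}|\ge c\,\varepsilon^{-2}$. The points $p_i$ become dense by (4), and $\varepsilon^{-2}$ is a constant multiple of $N^{2/(n-2)}$. ∎
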